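\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\longto}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}

\title[$F$-signature as a relative HK multiplicity]{The $F$-signature as a
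relative Hilbert-Kunz multiplicity, and rational curves on globally
$F$-regular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(R,\fm)$ be an $F$-finite local domain which is $F$-regular on its
punctured spectrum. We prove that the $F$-signature of $R$ equals
$e_{HK}(I)-e_{HK}(I:\fm)$ for some irreducible $\fm$-primary ideal $I$.
For these rings this answers a question of Watanabe and Yoshida. It follows
that $F$-regular rings are strongly $F$-regular, and we prove this for all
excellent rings.

The same method, applied to a single graded piece of a Frobenius power,
shows that projective globally $F$-regular varieties are rationally chain
connected, in every dimension and every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime and $q=p^e$. A {\em local pair} $(R,\fm)$ is an
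$F$-finite Noetherian local domain of characteristic $p$, with residue field
$k$ and dimension $d$. Our main result expresses the $F$-signature of a
local pair through two Hilbert-Kunz (HK) multiplicities.

The HK multiplicity of an ideal $I$ of finite colength is
$e_{HK}(I)=\lim_e\ell(R/I^{[q]})/q^d$ (Monsky [M]). The $F$-signature $s(R)$
is the limiting proportion of $F^e_*R$ which is a free direct summand
([HL], [Tu]). Watanabe and Yoshida [WY] studied the infimum of the
{\em relative} HK multiplicities $e_{HK}(I)-e_{HK}(I')$, where
$I\subsetneq I'$, and raised the question whether it is attained. Polstra and
Tucker [PT] proved that the infimum is $s(R)$. It is known to be attained for
$\Q$-Gorenstein rings and in some further cases (see [WY], [PT], [AP]).

The question is tied to an older one of Hochster and Huneke. A ring is
{\em weakly $F$-regular} if all its ideals are tightly closed, and
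{\em $F$-regular} if all its localizations are weakly $F$-regular. Strongly
$F$-regular rings have both properties, and one asks for the converse. This
was proved in dimension three by Williams [W], for graded rings over a field
by Lyubeznik and Smith [LS], and for $F$-regular rings of dimension four by
Aberbach and Polstra [AP], using the minimal model program for threefolds.
In arbitrary dimension the closest result is due to Aberbach, Huneke and
Polstra.

\vspace{8pt}
\noindent{\bf Theorem B [AHP]}.\quad{\em An excellent weakly $F$-regular local
ring, with a canonical module, is strongly $F$-regular if its anti-canonical
algebra is Noetherian on the punctured spectrum.}
\vspace{8pt}

We need no hypothesis of finite generation and no bound on the dimension.

\begin{thm}\label{t1}{\em (Main Theorem)}.\quad Let $(R,\fm)$ be a local pair
such that $R_P$ is $F$-regular for every prime $P\neq\fm$. Then there is an
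irreducible $\fm$-primary ideal $I$ with
$$s(R)=e_{HK}(I)-e_{HK}(I:\fm).$$
In particular this holds for every strongly $F$-regular local pair.
\end{thm}

\begin{cor}\label{c1} Every excellent $F$-regular ring is strongly
$F$-regular. For algebras of finite type over an uncountable field, weak
$F$-regularity, $F$-regularity and strong $F$-regularity are equivalent.
\end{cor}

The method also settles a global question.

\begin{thm}\label{t2} A projective globally $F$-regular variety over an
algebraically closed field of characteristic $p>0$ is rationally chain
connected.
\end{thm}

For threefolds and $p\geq 11$ this is the main theorem of [GLP]. Other cases,
among them $\Q$-Gorenstein varieties of Picard number one, are treated in
[LFG, Section~6].

\vspace{5pt}
We describe the proofs. They have two points of contact with the construction of the
HK density function of a graded domain by Trivedi and Watanabe [TW], which
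extends [Tr].

The first is to work with the sheaves $\sO(mD)$ of a divisor $D$ which is
not Cartier. One rounds $m$ to a multiple of a fixed integer. The change
is controlled by finitely many generic isomorphisms, so it alters Frobenius
lengths only by terms of lower order. Similar arguments appear in Theorem~\ref{fgl} and in
Step~3 of the proof of the Main Theorem.

The second, which we use for Theorem~\ref{t2}, is to measure a Frobenius length one degree at a time, with
the normalization $q^{d-1}$, on an interval which does not depend on $q$. Now
$q^{d-1}=[K:K^q]$, where $K$ is the function field of $\Proj R$. So if the
$F$-signature is positive, then a {\em single} degree supplies splittings for
a fixed fraction of a basis of $K$ over $K^q$ (Proposition~\ref{dens}).

The proofs rest on a rank count, the Main Lemma~\ref{ML}. If we multiply such a
partial basis by enough powers of one element, the products are linearly
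dependent. On the other hand, a section of high degree which is not integral
over the sections of low degree would make them independent. This bounds the
degrees needed to generate a ring $\oplus_mH^0(mD)$ up to a finite extension.
In particular it gives the finite generation asked for in
[AHP, Conjecture~1.2]. The count is a linear form of the pigeonhole principle
of Diophantine approximation, which was used for monoid algebras by Datta,
Schwede and Tucker [DST]. For the order of a torsion divisor class, the bound
$1/s(R)$ is due to Carvajal-Rojas [C].

The Main Theorem then follows from the annihilators of local cohomology found
in [AHP] and a duality argument. For Theorem~\ref{t2} we pass to a birational
model which has a contraction transversal to the maximal rationally chain
connected fibration.

\section{Preliminaries}

\begin{notations} Let $K$ be a field of characteristic $p$. A {\em $q$-map} of
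$K$ is an additive map $\phi:K\longto K$ with $\phi(g^qh)=g\phi(h)$. Thus
$q$-maps are the linear forms on the $K$-vector space $F^e_*K$, which has
dimension $[K:K^q]$.

For a Weil divisor $D$ on a normal integral Noetherian scheme $X$, we regard
$\sO_X(D)$ as a subsheaf of the function field $K$, and we write $H^0(D)$ for
its global sections. If $D=\sum a_iD_i$ with distinct prime divisors $D_i$, we
put $D^{\rm abs}=\sum|a_i|D_i$. For a $q$-map $\phi$ and Weil divisors $C$, $D$
we have
\begin{equation}\label{tw}
\phi(\sO_X(C))\subseteq\sO_X\quad\Longrightarrow\quad
\phi(\sO_X(C+qD))\subseteq\sO_X(D).
\end{equation}
Indeed this can be checked at the points of codimension one, where $D$ is
principal.
\end{notations}

\begin{defn} A normal variety $X$ over an algebraically closed field is
{\em globally $F$-regular} if, for every effective Weil divisor $C$, there are
$q$ and a $q$-map $\theta$ of its function field with $\theta(1)=1$ and
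$\theta(\sO_X(C))\subseteq\sO_X$.
\end{defn}

For a local pair $(R,\fm)$, let $E$ be the injective hull of $k$ and let $u$
generate its socle. We write $F^e(-)$ for base change along the $e$-th
Frobenius, and $z^q\in F^e(M)$ for the image of $z\in M$. Let
$$I_e=\{g\in R\mid\psi(g)\in\fm\ \mbox{for all}\ \psi\in\Hom_R(F^e_*R,R)\}
\supseteq\fm^{[q]}.$$
We use the following standard facts.
\begin{enumerate}
\item[(F1)] $I_e$ is the annihilator of $u^q\in F^e(E)$, and
$s(R)=\lim_e\ell(R/I_e)/q^d$ ([Tu], [PT]). Moreover $s(R)>0$ if and only if
$R$ is strongly $F$-regular ([AL]).
\item[(F2)] Ideals $I\subseteq I'$ of finite colength have the same HK
multiplicity if and only if $I'\subseteq I^*$ ([HH1, Theorem~8.17]).
\item[(F3)] $R$ has a canonical module. If $R$ is weakly $F$-regular then it is
normal and Cohen-Macaulay ([HH1], [HH2]).
\item[(F4)] Every finitely generated submodule of $E$ lies in a submodule
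isomorphic to $R/I$, with $I$ irreducible and $\fm$-primary ([Ho]).
\end{enumerate}

\begin{lemma}\label{err} Let $(R,\fm)$ be a local pair and $0\neq c\in R$.
There is a constant $C_c$ such that
$\ell((\fa:c)/\fa)\leq C_c\,q^{d-1}$, for all $q$ and all ideals
$\fa\supseteq\fm^{[q]}$.
\end{lemma}
\begin{proof} The kernel and the cokernel of $c$ on $R/\fa$ have the same
length. The cokernel is a quotient of $R/(\fm^{[q]}+cR)$, and $\dim R/cR<d$.
\end{proof}

\section{The section rings of Weil divisors}

In this section we prove two finite generation statements, one local and one
projective. Both rest on the following lemma, whose proof is postponed to
Section~5.

\begin{lemma}\label{ML}{\em (Main Lemma)}.\quad Let $L$ be a field with
$[L:L^p]<\infty$. Let $S=\oplus_{m\geq0}V_mT^m$ be a graded subring of $L[T]$
and let $\rho\geq1$ be an integer. Suppose that for every integer $c\geq0$
there are $q$, elements $b_1,\ldots,b_a\in L$ and $q$-maps
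$\phi_1,\ldots,\phi_a$ of $L$ such that
\begin{enumerate}
\item $\phi_\alpha(b_\beta)=\delta_{\alpha\beta}$,
\item $(\rho+1)a>[L:L^q]$, and
\item $\phi_\alpha(b_\beta V_m)\subseteq V_j$ whenever $j\geq1$ and
$|m-qj|\leq c$.
\end{enumerate}
Then a discrete valuation of $L(T)$ which is nonnegative on $V_jT^j$ for
$0\leq j\leq\rho$ is nonnegative on $S$.
\end{lemma}

\begin{cor}\label{fin} In Lemma~\ref{ML}, suppose in addition that $V_0$ is
excellent, that each $V_m$ is a finite $V_0$-module, and that $L$ is finitely
generated over the fraction field of $V_0$. Then $S$ is a finite module over
$B=V_0[V_1T,\ldots,V_\rho T^\rho]$. In particular $S$ is a finitely generated
$V_0$-algebra.
\end{cor}
\begin{proof} The ring $B$ is an excellent domain, and $L(T)$ is finitely
generated over its fraction field. Hence the integral closure of $B$ in $L(T)$
is finite over $B$, and it is the intersection of the discrete valuation rings
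of $L(T)$ containing $B$. By the Main Lemma it contains $S$.
\end{proof}

\begin{thm}\label{fgl} Let $(R,\fm)$ be a strongly $F$-regular local pair and
let $D$ be a Weil divisor on $\Spec R$. Then $\oplus_{m\geq0}H^0(mD)$ is a
finite module over its subalgebra generated in degrees $\leq1/s(R)$.
\end{thm}
\begin{proof} We apply Corollary~\ref{fin} to the fraction field $K$ of $R$,
with $V_m=H^0(mD)$ and $\rho=\lfloor1/s(R)\rfloor$. Note that $F$-finite rings
are excellent.

Given $c$, choose $0\neq g\in R$ with $\dv(g)\geq cD^{\rm abs}$. Choose
$b_1,\ldots,b_a\in R$ such that the $gb_\beta$ give a $k$-basis of
$F^e_*((gR+I_e)/I_e)$. By the definition of $I_e$, there are
$\psi_\alpha\in\Hom_R(F^e_*R,R)$ with
$\psi_\alpha(gb_\beta)\equiv\delta_{\alpha\beta}$ modulo $\fm$. Multiplying by
the inverse matrix, we may assume $\psi_\alpha(gb_\beta)=\delta_{\alpha\beta}$.
Extend $\psi_\alpha$ to $K$ and put $\phi_\alpha(z)=\psi_\alpha(gz)$. Then (1)
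holds.

If $|m-qj|\leq c$ then $gb_\beta V_m\subseteq H^0(qjD)$, so (3) follows from
(\ref{tw}). Finally $[K:K^q]=[k:k^q]q^d$. By Lemma~\ref{err} and (F1),
$$\frac{a}{[K:K^q]}=\frac{\ell(R/(I_e:g))}{q^d}\longto s(R)>\frac1{\rho+1},$$
so (2) holds for large $q$.
\end{proof}

\begin{notations}\label{n2} In the rest of the section $X$ is a projective
globally $F$-regular variety of dimension $n\geq1$ over an algebraically closed
field $k$, with function field $K$. We fix a very ample divisor $H$ and put
$R=\oplus_{m\geq0}H^0(mH)T^m$, with graded maximal ideal $\fm$. This ring is
strongly $F$-regular ([Sm, Theorem~3.10]). The ideals $I_e$, defined as before,
are homogeneous, because $\Hom_R(F^e_*R,R)$ is spanned by homogeneous maps.
Consider the step functions
$$f_e(x)=\frac{1}{q^{n}}\,\ell(R/\fm^{[q]})_{\lfloor xq\rfloor}
\quad\mbox{and}\quad
h_e(x)=\frac{1}{q^{n}}\,\ell(R/I_e)_{\lfloor xq\rfloor}.$$
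The $f_e$ are the functions which converge to the HK density function of
$(R,\fm)$ in [TW].
\end{notations}

\begin{prop}\label{dens} There is $\sigma>0$ such that, for all large $q$,
there are $b_1,\ldots,b_a\in K$ and $q$-maps $\phi_1,\ldots,\phi_a$ of $K$ with
$$a\geq\sigma[K:K^q],\qquad\phi_\alpha(b_\beta)=\delta_{\alpha\beta},\qquad
\phi_\alpha(b_\beta\sO_X)\subseteq\sO_X.$$
\end{prop}
\begin{proof} By [TW, Lemma~2.3], all the $f_e$ are supported in one interval
$[0,\tilde m]$. We have $0\leq h_e\leq f_e$, and
$\int_0^\infty h_e=\ell(R/I_e)/q^{n+1}$ tends to $s(R_\fm)>0$. Put
$\sigma=s(R_\fm)/(2\tilde m)$. Then for each large $q$ there is a degree $l$
with
$$a:=\ell(R/I_e)_l\geq\sigma q^n=\sigma[K:K^q].$$

Let $b_1T^l,\ldots,b_aT^l\in R_l$ give a basis of $(R/I_e)_l$. Consider the
homogeneous $\psi\in\Hom_R(F^e_*R,R)$ which send $R_{l+qm}$ to $R_m$ for all
$m$. Their restrictions $F^e_*R_l\longto k$ form a vector space of linear forms
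with common kernel $(I_e)_l$. So we can choose such maps with
$\psi_\alpha(b_\beta T^l)=\delta_{\alpha\beta}$.

Extend $\psi_\alpha$ to $K(T)$ and put $\phi_\alpha(z)=\psi_\alpha(zT^l)$, for
$z\in K$. This is homogeneous of degree $0$, so it lies in $K$. If $g\in\fm$ is
homogeneous and $z\in R[1/g]_0$, then $b_\beta zT^l\in R[1/g]$, and hence
$\phi_\alpha(b_\beta z)\in R[1/g]_0$.
\end{proof}

\begin{thm}\label{fgp} For any two Weil divisors $D_1$, $D_2$ on $X$, the
$k$-algebra $\oplus_{i,i'\geq0}H^0(iD_1+i'D_2)$ is finitely generated.
\end{thm}
\begin{proof} We apply Corollary~\ref{fin} with $L=K(y)$, where $y$ is a
variable, and
$$V_m=\bigoplus_{i+i'=m,\ i,i'\geq0}H^0(iD_1+i'D_2)\,y^i.$$
Let $C=D_1^{\rm abs}+D_2^{\rm abs}$. Fix a $q_0$-map $\theta$ of $K$ with
$\theta(1)=1$ and $\theta(\sO_X(C))\subseteq\sO_X$. Fix an integer
$\rho\geq2[L:L^{q_0}]/\sigma$.

Given $c$, take a large power $q_1\geq2c+2$ of $p$. Let $b_\beta$,
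$\phi_\alpha$ be given by Proposition~\ref{dens} for $q_1$. Put $q=q_0q_1$ and
$G=\lceil q_1/2\rceil$, so that $G+c\leq q_1$. For $0\leq h<G$ let
$\Phi_{\alpha,h}$ be the $q$-map of $L$ determined by
$$\Phi_{\alpha,h}(zy^l)=\begin{cases}\theta(\phi_\alpha(z))\,y^{(l-h)/q}&
\mbox{if}\ q\mid l-h,\\ 0&\mbox{otherwise,}\end{cases}\qquad(z\in K,\ l\geq 0).$$
These $aG$ maps and the elements $b_\beta y^g$, $0\leq g<G$, satisfy (1). They
satisfy (2), because $aG\geq(\sigma/2)[L:L^{q_1}]$ and
$[L:L^q]=[L:L^{q_0}][L:L^{q_1}]$.

For (3), let $z\in H^0(iD_1+i'D_2)$ with $i,i'\geq0$ and $|i+i'-qj|\leq c$.
The element $\Phi_{\alpha,h}(b_\beta y^g\cdot zy^i)$ is zero unless
$i+g-h=qi_1$ for an integer $i_1$. In that case put $i_1'=j-i_1$. Both
$|i-qi_1|$ and $|i'-qi_1'|$ are less than $G+c\leq q_1$. It follows that
$i_1,i_1'\geq0$ and that
$$z\in H^0(q_1(q_0D+C)),\quad\mbox{where}\quad D=i_1D_1+i_1'D_2.$$
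Applying (\ref{tw}) twice, we get $\phi_\alpha(b_\beta z)\in H^0(q_0D+C)$ and
$\theta(\phi_\alpha(b_\beta z))\in H^0(D)$. Therefore
$\Phi_{\alpha,h}(b_\beta y^g\cdot zy^i)\in H^0(D)y^{i_1}\subseteq V_j$.
\end{proof}

\section{The Main Theorem}

Throughout this section $(R,\fm)$ is a local pair. We use the following
result. It is [AHP, Theorem~2.6], whose hypotheses are verified, in the
present situation, in the proof of [AHP, Corollary~2.7].

\begin{thm}\label{ahp}{\em (Aberbach-Huneke-Polstra)}.\quad Suppose $R$ is
normal and Cohen-Macaulay, with $d\geq3$ and canonical module $\omega$. Suppose
that, for every prime $P\neq\fm$, the ring $R_P$ is strongly $F$-regular and
has a Noetherian anti-canonical algebra. Then there are $\mu\geq1$, an ideal
$\fb\simeq\omega^{(-\mu)}$ of pure height one and a system of parameters
$z_1,\ldots,z_d$ such that
$$(z_1^n,\ldots,z_t^n)\,H^j_\fm(R/\fb^{(n)})=0,\quad\mbox{for all}\quad
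n\geq1,\quad3\leq t\leq d,\quad0\leq j\leq d-t+1.$$
\end{thm}

\begin{lemma}\label{par} Suppose $R$ is normal and Cohen-Macaulay, with
$d\geq2$, and strongly $F$-regular on the punctured spectrum. Let
$J\subsetneq R$ be a canonical ideal. Then there are $\mu\geq1$, an ideal
$\fb\simeq J^{(-\mu)}$ and a system of parameters $x_1,\ldots,x_d$ such that
\begin{enumerate}
\item[(a)] $x_1,x_2\in JJ^{-1}$, and
\item[(b)] $(x_1^n,\ldots,x_{i+2}^n)\Ext^i_R(\fb^{(n)},J)=0$, for $n\geq1$ and
$1\leq i\leq d-2$.
\end{enumerate}
Moreover $\Ext^i_R(\fb^{(n)},J)=0$ for $i\geq d-1$.
\end{lemma}
\begin{proof} The last assertion holds because $\fb^{(n)}$ has depth at least
$2$. No prime of height one contains $JJ^{-1}$. This settles the case $d=2$,
where (b) is empty.

Let $d\geq3$. By Theorem~\ref{fgl}, the hypotheses of Theorem~\ref{ahp} hold.
For $1\leq i\leq d-2$, the Matlis dual of $\Ext^i_R(\fb^{(n)},J)$ is
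$$H^{d-i}_\fm(\fb^{(n)})\simeq H^{d-i-1}_\fm(R/\fb^{(n)}),$$
which is killed by $z_1^n,\ldots,z_{i+2}^n$. The ideal
$\fa_t=(z_1,\ldots,z_t)^d$ has height $t$, and
$\fa_t^n\subseteq(z_1^n,\ldots,z_t^n)$. By prime avoidance there is a system of
parameters with $x_1,x_2\in\fa_3\cap JJ^{-1}$ and $x_t\in\fa_t$ for $t\geq3$.
It satisfies (a) and (b).
\end{proof}

\begin{notations} Fix $x_1,\ldots,x_d$ as in Lemma~\ref{par}. For a module or
a complex $M$, let $H^i(l;M)$ denote the Koszul cohomology of
$x_1^l,\ldots,x_d^l$ on $M$. For a module,
$H^d(l;M)=M/(x_1^l,\ldots,x_d^l)M$. The transition map
$H^i(l;M)\longto H^i(l+n;M)$ multiplies the component indexed by
$\Lambda\subseteq\{1,\ldots,d\}$ by $\prod_{j\in\Lambda}x_j^n$. We say that a
class {\em dies in $n$ steps} if this map kills it, and that it {\em dies} if
it does so for some $n$.
\end{notations}

If $|\Lambda|>d-r$ then $\Lambda$ meets $\{1,\ldots,r\}$. Hence, for a module
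$M$ and $i>d-r$,
\begin{equation}\label{kos}
(x_1^n,\ldots,x_r^n)M=0\quad\Longrightarrow\quad H^i(l;M)\ \mbox{dies in $n$
steps, for all $l$.}
\end{equation}

Bounds of this kind were introduced for the study of $F$-regularity in [AP].
Step~1 below is a form of the argument of Williams [W].

\vspace{8pt}
\noindent\underline{Proof of the Main Theorem~\ref{t1}}:\quad We use induction
on $d$.

Suppose that $R$ is not weakly $F$-regular, so that $s(R)=0$. Every proper
ideal is an intersection of irreducible $\fm$-primary ideals, so one of these,
say $I$, is not tightly closed. Then $(I:\fm)\subseteq I^*$, and (F2) gives the
theorem.

So we may assume that $R$ is weakly $F$-regular, and hence normal and
Cohen-Macaulay. If $d\leq1$ then $R$ is regular and we take $I=\fm$. Let
$d\geq2$. For $P\neq\fm$, the induction hypothesis and (F2) give $s(R_P)>0$, so
$R_P$ is strongly $F$-regular. Thus Lemma~\ref{par} applies.

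\vspace{5pt}
\noindent\underline{Step 1}.\quad{\em The kernel of
$H^d(l;F^e(J))\longto H^d(l;J^{(q)})$ dies in $2q$ steps.}

Consider the exact sequences
$$0\longto Q'\longto F^e(J)\longto J^{[q]}\longto0,\qquad
0\longto J^{[q]}\longto J^{(q)}\longto Q\longto0.$$
Let $x$ be $x_1$ or $x_2$, and write $x=\sum a_ia_i'$ with $a_i\in J$ and
$a_i'\in J^{-1}$. Multiplication by $x$ on $J$ factors through a free module.
Hence so does multiplication by $x^q$ on $F^e(J)$, and $x^q$ kills the torsion
module $Q'$. For $z\in J^{(q)}$ we have $(a_i')^qz\in R$, so
$x^qz=\sum a_i^q\,(a_i')^qz\in J^{[q]}$. Thus $x^q$ also kills $Q$.

By (\ref{kos}), both $H^{d-1}(l;Q)$ and $H^d(l;Q')$ die in $q$ steps, for all
$l$. The two long exact sequences now give the assertion.

\vspace{5pt}
\noindent\underline{Step 2}.\quad{\em For $n\geq1$, a class in
$H^d(l;J^{(\mu n+1)})$ which dies does so in $dn$ steps.}

Let $C=\RHom_R(\fb^{(n)},J)$ and $C'=\tau^{\geq1}C$. Since
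$H^0(C)\simeq J^{(\mu n+1)}$, we have exact sequences
\begin{equation}\label{es}
H^{d-1}(l;C')\longto H^d(l;J^{(\mu n+1)})\longto H^d(l;C),
\end{equation}
compatible with the transition maps.

The Koszul cochain complex of $C$ is $\RHom_R(K_\bullet\otimes\fb^{(n)},J)$,
where $K_\bullet$ is the Koszul chain complex of $x_1^l,\ldots,x_d^l$. The
homology of $K_\bullet\otimes\fb^{(n)}$ has finite length. So local duality
gives
$$H^d(l;C)\simeq\Hom_R\big(\fb^{(n)}/(x_1^l,\ldots,x_d^l)\fb^{(n)},\,E\big).$$
The transition maps of these modules are dual to the natural surjections, so
they are injective. Therefore a class in the middle term of (\ref{es}) which
dies comes from $H^{d-1}(l;C')$.

The module $H^{d-1}(l;C')$ has a filtration, compatible with the transition
maps, whose factors are subquotients of
$$H^{d-1-i}\big(l;\Ext^i_R(\fb^{(n)},J)\big),\qquad1\leq i\leq d-2.$$
As $d-1-i>d-(i+2)$, each of these dies in $n$ steps, by Lemma~\ref{par}~(b)
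and (\ref{kos}). Hence $H^{d-1}(l;C')$ dies in $(d-2)n$ steps.

\vspace{5pt}
\noindent\underline{Step 3}.\quad{\em Fix $0\neq c\in J^\mu$ and let $q>\mu$.
If $\xi\in H^d(l;J^{(q)})$ dies, then $c\xi$ dies in $dq$ steps.}

Write $q=\mu n+1+r$, with $n\geq1$ and $0\leq r<\mu$. Multiplication by $c$ on
$J^{(q)}$ factors as
$$J^{(q)}\subseteq J^{(\mu n+1)}\stackrel{c}{\longto}J^{(q)}.$$
Now apply Step~2, noting that $n\leq q$.

\vspace{5pt}
\noindent\underline{Step 4}.\quad We have
$E=H^d_\fm(J)=\varinjlim_tH^d(t;J)$. Let $\nu\in H^d(t;J)$ represent $u$. The
functor $F^e$ is right exact and commutes with direct limits, so
$$F^e(H^d(t;J))=H^d(tq;F^e(J))\quad\mbox{and}\quad
F^e(E)=\varinjlim_lH^d(l;F^e(J)).$$
Let $q>\mu$ and $g\in I_e$. By (F1) the class $g\nu^q$ dies, and hence so does
its image in $H^d(tq;J^{(q)})$. By Steps~3 and~1, the class $cg\nu^q$ dies in
$(d+2)q$ steps. In other words, it becomes zero in $F^e(N)$, where
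$$N=H^d(t+d+2;J).$$

The module $N$ is finitely generated and independent of $q$. By (F4), its image
in $E$ lies in a submodule $R/I$, with $I$ irreducible and $\fm$-primary. Let
$\delta\in R$ represent $u\in R/I$, so that $(I:\fm)=I+\delta R$. Put
$\fa=(I^{[q]}:\delta^q)$, which contains $\fm^{[q]}$. The maps
$N\longto R/I\longto E$ give
$$cI_e\subseteq\fa\subseteq I_e.$$
By Lemma~\ref{err}, $\ell(I_e/\fa)\leq C_c\,q^{d-1}$. Since
$\ell(R/\fa)=\ell(R/I^{[q]})-\ell(R/(I:\fm)^{[q]})$, we obtain
$$\ell(R/I_e)=\ell(R/I^{[q]})-\ell(R/(I:\fm)^{[q]})+O(q^{d-1}).$$
Dividing by $q^d$ and using (F1) proves the theorem.\hfill$\Box$

\section{Proof of the Main Lemma}

We keep the notation of Lemma~\ref{ML}. Let $w$ be a discrete valuation of
$L(T)$ which is nonnegative on $V_jT^j$ for $0\leq j\leq\rho$. Suppose it is
not nonnegative on $S$. Let $m$ be the {\em least} degree in which there is
$v\in V_m$ with $w(vT^m)<0$. Then $m>\rho$.

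Take $q$, $b_\beta$ and $\phi_\alpha$ as in the hypothesis, for $c=\rho m$.
Write $q=im+r$ with $0\leq r<m$, and put $U=v^i$. For $|j|\leq\rho$ define the
$a\times a$ matrix
$$\Theta_j=\big(\phi_\alpha(b_\beta U^j)\,T^j\big)_{\alpha,\beta}.$$
By (1), $\Theta_0$ is the identity matrix.

\vspace{5pt}
\noindent{\bf Claim}.\quad For $1\leq j\leq\rho$, the entries of $\Theta_j$
have $w\geq0$, and the entries of $\Theta_{-j}$ have $w>0$.

\vspace{5pt}
\noindent\underline{Proof of the claim}:\quad We have $U^j\in V_{ijm}$ and
$|ijm-qj|=jr\leq c$. By (3), the entries of $\Theta_j$ lie in $V_jT^j$.

Next, $q-ij\geq0$ and $U^{-j}=v^{-q}v^{q-ij}$. Hence
$$\phi_\alpha(b_\beta U^{-j})\,T^{-j}=
\frac{\phi_\alpha(b_\beta v^{q-ij})\,T^{m-j}}{vT^m}.$$
Here $v^{q-ij}\in V_{m(q-ij)}$, and $m(q-ij)=q(m-j)+jr$. By (3), the numerator
lies in $V_{m-j}T^{m-j}$. So it has $w\geq0$, by the minimality of $m$. The
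denominator has $w<0$. This proves the claim.

\vspace{5pt}
Consider the block matrix $\Theta=(\Theta_{l-h})_{0\leq h,l\leq\rho}$, of size
$(\rho+1)a$. By the claim its entries lie in the valuation ring of $w$. Modulo
the maximal ideal of that ring it is upper triangular, with $1$ on the
diagonal. Therefore $\Theta$ is invertible.

Conjugating $\Theta$ by a diagonal matrix of powers of $T$, we get the matrix
with entries
$$\phi_\alpha\big(U^{-h}\cdot b_\beta U^l\big).$$
These are the values of the linear forms $z\mapsto\phi_\alpha(U^{-h}z)$ on the
vectors $b_\beta U^l$ of $F^e_*L$. So the rank of $\Theta$ is at most
$[L:L^q]$, which contradicts (2).\hfill$\Box$

\section{Rational curves on globally $F$-regular varieties}

Here we prove Theorem~\ref{t2}. Varieties are defined over an algebraically
closed field $k$, and points are closed unless we say otherwise. The first
lemma uses the method of Cascini, Tanaka and Xu [CTX] for restricting a trace
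map to a subvariety.

\begin{lemma}\label{rat} Let $f:Y\longto Z$ be a morphism of projective
varieties, with $Y$ globally $F$-regular. Let $W$ be an irreducible component,
of positive dimension, of a fibre $Y_z$. Then every point of $W$ lies on a
rational curve in $W$.
\end{lemma}
\begin{proof} Let $H$ be an effective very ample divisor on $Y$. Give $W$ the
reduced structure, and let $\sI$ be its ideal in the scheme $Y_z$. Choose $r$
such that $\sI^r=0$ at the generic point of $W$. Let $\overline W$ be the
normalization of $W$. Choose $b\geq1$ such that $\sI(bH)$ is globally generated
and the conductor of $\overline W\longto W$, twisted by $bH$, has a nonzero
section. Put $l=rb+1$.

For some $q$ there is a surjection $F^e_*\sO_Y(lH)\longto\sO_Y$. Let $\psi$ be
its composite with $\sO_Y\longto\sO_W$. A map to $\sO_W$ is zero if and only if
it is zero at the generic point of $W$.

Let $\fm_z$ be the maximal ideal of $\sO_{Z,z}$. We have $\psi(g\,\cdot)=0$ for
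$g\in\fm_z^{[q]}$. So there is $g\in\sO_{Z,z}$ such that
$\psi_1=\psi(g\,\cdot)$ is nonzero and vanishes on $\fm_z\sO_Y(lH)$. Thus
$\psi_1$ is a nonzero map $F^e_*\sO_{Y_z}(lH)\longto\sO_W$.

Take a product $\gamma$ of global sections of $\sI(bH)$, with as many factors
as possible, such that $\psi_1(\gamma\,\cdot)\neq0$. It has $i<r$ factors. By
maximality, $\psi_1(\gamma\,\cdot)$ factors through $F^e_*\sO_W((l-ib)H)$.
Multiplying by the section of the conductor, we get a nonzero map
$$F^e_*\sO_{\overline W}(l'H)\longto\sO_{\overline W},\qquad
l'=l-(i+1)b\geq1.$$
It is $\sO_{\overline W}$-linear, since it is so at the generic point.

By duality for the Frobenius map on the smooth locus,
$(1-q)K_{\overline W}-l'H$ is linearly equivalent to an effective divisor. A
general complete intersection curve in $\overline W$ lies in the smooth locus,
and so $K_{\overline W}$ has negative degree on it. By the theorem of Miyaoka
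and Mori ([K, II.5.8]), each point of such a curve lies on a rational curve
whose degree is bounded in terms of the numerical class of that curve. Hence
rational curves of bounded degree cover a dense subset of $W$. They specialize
to unions of rational curves, so they cover $W$.
\end{proof}

\begin{prop}\label{hor} Let $X$ be a projective globally $F$-regular variety.
Let $\Sigma\subset X$ be a nonempty closed subset which is disjoint from a
nonzero effective Weil divisor $M$. Then some rational curve in $X$ meets
$\Sigma$ and is not contained in $\Sigma$.
\end{prop}
\begin{proof} Fix a very ample divisor $A$. By Theorem~\ref{fgp}, the ring
$$S=\oplus_{a,b\geq0}S_{a,b},\qquad S_{a,b}=H^0(aA-bM),$$
is finitely generated. Note that $S_{0,b}=0$ for $b>0$.

By a {\em section} we mean a nonzero $v\in S_{a,b}$ with $a>0$, together with
its bidegree. Its {\em slope} is $b/a$. We put
$$E_v=\dv(v)+aA-bM\geq0,\qquad X_v=X\setminus\Supp E_v.$$
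Then $X_{vv'}=X_v\cap X_{v'}$. On $X\setminus M$, the element $v$ is a section
of the line bundle $\sO(aA)$, and $x\in X_v$ means that it does not vanish at
$x$. Fix sections $g_1,\ldots,g_r$ which generate $S$.

\vspace{5pt}
\noindent\underline{Step 1}.\quad{\em A threshold.}

Let $x\in X\setminus M$. For large $a$ some element of $S_{a,1}$ does not
vanish at $x$. The same function, viewed in $S_{a,0}$, is a section $h_x$ of
slope $0$. The set $X_{h_x}$ is an affine neighbourhood of $x$, disjoint from
$M$.

Let $t(x)$ be the largest slope of a generator which does not vanish at $x$.
Writing sections as sums of monomials, we see that every section of slope
$>t(x)$ vanishes at $x$. In particular $t(x)>0$. For rational $s\in[0,t(x)]$,
some product $v=h_x^ig_l^j$ has slope $s$ and does not vanish at $x$. If
$s<t(x)$ we can take $i>0$, and then $X_v$ is affine and disjoint from $M$.

The function $t(x)$ takes finitely many values. Let $t=t(x_0)$ be its minimum
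on $\Sigma$, where $x_0\in\Sigma$. Choose a rational $t'$, with $0<t'<t$, such
that no generator has its slope in $[t',t)$.

\vspace{5pt}
\noindent\underline{Step 2}.\quad{\em Two models.}

For $s\in\{t',t\}$ let $S(s)=\oplus_{b=sa}S_{a,b}$. This ring is spanned by the
monomials of slope $s$, so it is finitely generated, by Gordan's lemma. Put
$Y=\Proj S(t')$ and $Z=\Proj S(t)$.

For a section $v$ of slope $s$ we have $S(s)[1/v]_0=\sO(X_v)$. Hence $Y$ and
$Z$ are normal projective varieties. They are covered by
$Y_v=\Spec\sO(X_v)$ and $Z_w=\Spec\sO(X_w)$, where $v$ has slope $t'$ and $w$
has slope $t$.

Let $X^\circ$ be the union of those $X_v$, with $v$ of slope $t'$, which are
affine and disjoint from $M$. For these we have $X_v=Y_v$. So $X^\circ$ is an
open subset of both $X$ and $Y$, and it contains $\Sigma$ by Step~1.

The $Y_v$ with $v$ a monomial already cover $Y$. Such a monomial has a factor
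of slope $<t'$ and a factor of slope $>t'$, hence $\geq t$. Some product $w$ of
powers of these two factors has slope $t$, and $\sO(X_w)\subseteq\sO(X_v)$. The
resulting maps $Y_v\longto Z_w$ agree at the generic point, so they glue to a
morphism $f:Y\longto Z$. For $x\in X^\circ$ and any section $w$ of slope $t$,
\begin{equation}\label{iff}
f(x)\in Z_w\quad\Longleftrightarrow\quad x\in X_w.
\end{equation}
Indeed $t(x)\geq t'$ forces $t(x)\geq t$, so some $w_0$ of slope $t$ does not
vanish at $x$. Near $x$ the map $f$ is the canonical map
$X_{w_0}\longto Z_{w_0}$, and both sides of (\ref{iff}) say that a ratio
$w^i/w_0^j$ of bidegree $(0,0)$ is a unit at $x$.

\vspace{5pt}
\noindent\underline{Step 3}.\quad{\em $Y$ is globally $F$-regular.}

Any effective divisor on $Y$ is bounded by the Cartier divisor $C$ of a section
$v_0$ of slope $t'$. We may take its bidegree so divisible that the $Y_v$, with
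$v$ of the same bidegree, cover $Y$. Choose a $q$-map $\theta$ with
$\theta(1)=1$ and $\theta(\sO_X(E_{v_0}))\subseteq\sO_X$. It sends
$$H^0(Y_v,\sO_Y(C))=(v/v_0)\,\sO(X_v)=H^0(X_v,\sO_X(E_{v_0}))$$
into $\sO(X_v)=\sO(Y_v)$. Hence $\theta(\sO_Y(C))\subseteq\sO_Y$.

\vspace{5pt}
\noindent\underline{Step 4}.\quad{\em The point $x_0$ is not isolated in its
fibre of $f$.}

Choose $w$ of slope $t$ with $x_0\in X_w$, and put $h=h_{x_0}$. Let $v=w^ih^j$
have slope $t'$, so that $i,j>0$. Near $x_0$ the map $f$ is given by the
inclusion of $B_0=\sO(X_w)$ in $B=\sO(X_v)$. Since $X$ is normal, $B_0$ is
integrally closed in $B$.

Suppose $x_0$ is isolated in its fibre. By Zariski's main theorem there is
$g\in B_0$ with $g(x_0)\neq0$ and $B_0[1/g]=B[1/g]$. Let $P$ be a component of
$E_h$. The subring $\sO(X_h)$ of $B$ contains a function with a pole along $P$,
because $A$ is very ample. Hence so does $B_0[1/g]$. This means that $P$ is a
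component of $E_w$, or that $g$ vanishes along $P$.

Therefore, for large $l$, the element $w'=gw^l$ is a section of slope $t$ with
$x_0\in X_{w'}$ and $\Supp E_h\subseteq\Supp E_{w'}$. For large $l'$, the
quotient $(w')^{l'}/h$ is then a section of slope $>t$ which does not vanish at
$x_0$. This contradicts $t(x_0)=t$.

\vspace{5pt}
\noindent\underline{Step 5}.\quad By Steps~3 and~4 and Lemma~\ref{rat}, there
is a rational curve $\Gamma'\subset Y$ through $x_0$ which is contracted by
$f$. Let $\Gamma$ be the closure of $\Gamma'\cap X^\circ$ in $X$. It is a
rational curve which meets $\Sigma$.

Suppose $\Gamma\subseteq\Sigma$. Then $\Gamma\subset X^\circ$ and
$f(\Gamma)=\{f(x_0)\}\subset Z_w$. By (\ref{iff}), $w$ is a nowhere vanishing
section of an ample line bundle on the complete curve $\Gamma$, which is
impossible.
\end{proof}

\noindent\underline{Proof of Theorem~\ref{t2}}:\quad Global $F$-regularity can
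be tested on one effective ample divisor with smooth complement
([SS, Theorem~3.9]). So it persists under an extension of algebraically closed
fields. Rational chain connectedness is unaffected by such an extension. Hence
we may assume that $k$ is uncountable.

We use the maximal rationally chain connected fibration of Campana and
Koll\'ar-Miyaoka-Mori ([K, IV.5.2]). This is a proper surjective morphism
$\pi:X^0\longto Z^0$, defined on a dense open subset of $X$. Its fibres are
rationally chain connected, and a very general fibre contains every rational
curve of $X$ which meets it. We may assume that $Z^0$ is affine.

Suppose $\dim Z^0>0$, and let $\Sigma=\pi^{-1}(z)$ be a very general fibre. It
is proper, hence closed in $X$. Choose a regular function $g$ on $Z^0$ which
has a zero and satisfies $g(z)\neq0$. Let $M$ be the closure in $X$ of the
divisor of $\pi^*g$ on $X^0$. Then $M\neq0$ and $M\cap\Sigma=\emptyset$, which
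contradicts Proposition~\ref{hor}. So $Z^0$ is a point, and $X=X^0$ is
rationally chain connected.\hfill$\Box$

\section{Applications and examples}

For rings which are not $F$-finite we use the following definition. A ring is
strongly $F$-regular if each of its local rings $R$ is a domain such that, for
every $0\neq c\in R$, the map $R\longto F^e_*R$ sending $1$ to $c$ is pure for
some $e$. This property descends along faithfully flat local maps. We also need
two known facts.
\begin{enumerate}
\item[(F5)] Strong $F$-regularity ascends along regular homomorphisms of
excellent local rings ([Ha, Lemma~3.28]).
\item[(F6)] A complete strongly $F$-regular local ring has a faithfully flat
local extension which is $F$-finite and strongly $F$-regular. It is given by
the $\Gamma$-construction of [HH2] (see [Mu, Theorem~3.4]).
\end{enumerate}

\begin{prop}\label{exc} Let $R$ be an excellent strongly $F$-regular local
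ring and let $\fb$ be an ideal of pure height one. Then
$\oplus_{n\geq0}\fb^{(n)}$ is a finitely generated $R$-algebra.
\end{prop}
\begin{proof} By (F5) and (F6) there is a faithfully flat local map
$R\longto R'$, with $R'$ $F$-finite and strongly $F$-regular. Reflexive hulls
commute with flat base change, so $\fb^{(n)}\otimes R'=(\fb R')^{(n)}$. The
algebra becomes finitely generated over $R'$, by Theorem~\ref{fgl}, and finite
generation descends.
\end{proof}

\noindent\underline{Proof of Corollary~\ref{c1}}:\quad We may assume that $R$
is local. If $R$ is $F$-finite, the Main Theorem and (F2) give $s(R)>0$, so $R$
is strongly $F$-regular.

In general we use induction on $\dim R$. The completion $\widehat R$ is weakly
$F$-regular ([HH2]) and has a canonical module. Let $Q$ be a nonmaximal prime
of $\widehat R$. Then $R_{Q\cap R}$ is strongly $F$-regular by induction, and
hence so is $\widehat R_Q$, by (F5). By Proposition~\ref{exc}, the
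anti-canonical algebra of $\widehat R_Q$ is Noetherian. Theorem~B of [AHP] now
shows that $\widehat R$, and therefore $R$, is strongly $F$-regular.

The second assertion follows from the first and the theorem of Murthy
([HH2, Theorem~8.1]), which says that a weakly $F$-regular algebra of finite
type over an uncountable field is $F$-regular.\hfill$\Box$

\begin{ex} The bound in Theorem~\ref{fgl} is sharp. Let $k$ be algebraically
closed and let $n\geq2$ be prime to $p$. Let $M_j\subset k[[x,y]]$ consist of
the series whose terms all have degree congruent to $j$ modulo $n$. The
Veronese ring $R=M_0$ has $s(R)=1/n$.

The modules $V_j=x^{-j}M_j$ are the $H^0(jD)$ for a Weil divisor $D$. Extend
the order valuation to a valuation $w$ with $w(T)=0$. Then $w$ is nonnegative
on $V_jT^j$ for $0\leq j<n$. But $x^{-n}\in V_n$, and $w(x^{-n}T^n)=-n$. So
$\oplus_jV_jT^j$ is not integral over its subalgebra generated in degrees $<n$.
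\end{ex}

\begin{rmk} The proof of the Main Theorem uses $F$-regularity at every
nonmaximal prime. It does not show that an arbitrary weakly $F$-regular local
ring is $F$-regular. Likewise, Theorem~\ref{t2} produces chains of rational
curves, and it does not address separable rational connectedness.
\end{rmk}

\end{document}
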